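\documentclass[a4paper, reqno]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\eps{\varepsilon}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\HH{\mathbb{H}}
\newcommand\A{\mathcal{A}}
\newcommand\bn{\mathbf{n}}
\newcommand\ba{\mathbf{a}}
\newcommand\bk{\mathbf{k}}
\newcommand\bv{\mathbf{v}}
\newcommand\SL{\operatorname{SL}}
\newcommand\hgt{\operatorname{ht}}
\newcommand\leg[2]{\left(\frac{#1}{#2}\right)}

\title{The Titchmarsh divisor problem in half-integral weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{Primary 11F37; Secondary 11F30, 11L20, 11M06}
\keywords{shifted primes, half-integral weight, quadratic $L$-functions, Kloosterman sums}

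\begin{abstract}
We show that the Fourier coefficients of a cusp form of half-integral weight cancel along shifted primes, with a power saving that holds for all shifts up to the length of the sum.
The argument works for every smooth bounded automorphic function on the metaplectic group.
It therefore also yields an asymptotic formula for central values of quadratic Dirichlet $L$-functions at shifted primes.
\end{abstract}
\maketitle

\section{Introduction}

Titchmarsh's divisor problem asks for the behaviour of
\[ \sum_{p \le x} \tau(p+h), \quad h \ge 1, \]
where $p$ runs over primes and $\tau(n)$ counts the divisors of $n$.
Linnik \cite{Lin} found the first unconditional asymptotic formula.
Fouvry \cite{Fou} and Bombieri, Friedlander and Iwaniec \cite{BFI} saved any power of $\log x$ in the error term, and Drappeau \cite{Dra} saved a power of $x$ on the generalized Riemann hypothesis.

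As $\tau(n)$ is a Fourier coefficient of an Eisenstein series, the question makes sense for any automorphic form.
This paper answers it for forms of half-integral weight.
Let $\varphi$ be a cusp form of weight $\kappa \in \frac12\Z$ for a group $\Gamma_0(R)$, $4 \mid R$, with arbitrary nebentypus, in the sense of Shimura \cite{Shi}.
It may be holomorphic or a Maass form, and we normalize its coefficients by
\[ \varphi(z) = \sum_{m \ge 1} \lambda(m) m^{\frac{\kappa-1}2} e(mz)
\quad\text{or}\quad
\varphi(z) = \sum_{m \ne 0} \frac{\lambda(m)}{|m|^{\frac12}} W_{\frac{\kappa m}{2|m|}, it}(4\pi|m|y) e(mx), \]
respectively, putting $\lambda(m) = 0$ for all other $m$.
Then $\lambda(m)$ is bounded in mean square, and the problem is to beat the bound $x^{1+\eps}$ for
\[ S^\pm(x;h) := \sum_{p \le x} \lambda(h \pm p) \log p. \]

For holomorphic forms on $\SL_2(\Z)$ this was achieved by Pitt \cite{Pit}, who proved
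\begin{equation}\label{eq:pitt}
S^+(x;-1) \ll x^{\frac{391}{392}+\eps}.
\end{equation}
Assing, Blomer and Li \cite[Theorem 1.3]{ABL} obtained an unspecified power saving for all newforms of integral weight and for shifts as large as $x$.
In half-integral weight, Duke and Iwaniec \cite{DuI} studied sums over unshifted primes, and Lester and Radziwi\l\l{} \cite{LR} treated a binary shifted convolution sum, but we know of no power saving along shifted primes.
The recent progress on correlations of multiplicative functions (see \cite{OA1, Wal, HLWW}) rests on their behaviour under multiplication by small primes, and coefficients of half-integral weight have no such property.
Our main result is the following.

\begin{thm}\label{thm:sharp}
There is an absolute constant $\delta > 0$ such that, for $0 < |h| \le x$,
\[ S^\pm(x;h) \ll x^{1-\delta}, \]
with an implied constant depending only on $\varphi$.
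\end{thm}

The range of $h$ is large enough to include the dual sum, so that
\[ \sum_{p < N} \lambda(N-p) \log p \ll N^{1-\delta}. \]
With a smooth weight, or with a fixed shift, we have explicit exponents.

\begin{thm}\label{thm:smooth}
Let $w$ be smooth and supported in $[\frac12,1]$. Then, for $0 < |h| \le \frac x4$,
\[ \sum_p w\Big(\frac px\Big) \lambda(h \pm p) \log p \ll_{\varphi,w,\eps} x^{\frac{31}{32}+\eps}. \]
For every fixed $h \ne 0$ we have $S^\pm(x;h) \ll_{\varphi,h,\eps} x^{\frac{287}{288}+\eps}$.
\end{thm}

Since integral weights are allowed, this also sharpens \eqref{eq:pitt}.
The proof gives both theorems, with the same exponents, for sums over all integers $n$ weighted by $\mu(n)$ or by any of the divisor functions $\tau_k(n)$.

The counterpart of $\tau(n)$ itself is given by the coefficients of the Eisenstein series of weight $\frac12$, which are essentially quadratic Dirichlet $L$-values (see \cite{GH}).
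If $m \equiv 2, 3 \pmod 4$ is positive and squarefree, let
\[ \mathcal L(m) := L\left(\tfrac12, \chi_{4m}\right), \]
where $\chi_{4m}$ is the character of the field $\mathbb Q(\sqrt m)$, and put $\mathcal L(m) := 0$ for all other $m$.
Jutila \cite{Jut} evaluated the mean of such central values over all discriminants and over prime discriminants.
To describe the mean over shifted primes, set
\begin{gather*}
\mathcal K(s) := \Big(\frac4\pi\Big)^{\frac s2} \frac{\Gamma(\frac14+\frac s2)}{\Gamma(\frac14)} \Big(1 - \frac1{2^{1+2s}}\Big) \frac{\zeta(1+2s)}s, \\
E_h(s) := \prod_{p \nmid 2h} \bigg( 1 - \frac1{p(p-1)} - \frac1{p^{2+2s}} - \leg hp \frac1{(p-1)p^{\frac12+s}} \bigg),
\end{gather*}
and let $P_h(u)$ be the residue of $\mathcal K(s) E_h(s) e^{us/2}$ at $s = 0$.
This is a linear polynomial with leading coefficient $\frac18 E_h(0) \asymp 1$.

\begin{thm}\label{thm:L}
There is an absolute constant $\delta > 0$ such that, for $0 < |h| \le x$,
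\[ \sum_{p \le x} \mathcal L(h \pm p) \log p = \int_{\substack{0<t<x \\ h \pm t > 0}} P_h(\log(h \pm t)) \, dt + O\big(x^{1-\delta}\big). \]
\end{thm}

For example,
\[ \sum_{p < N} \mathcal L(N-p) \log p = N P_N(\log N - 1) + O\big(N^{1-\delta}\big). \]
At one point the proof of Theorem \ref{thm:L} uses the result of the recent preprint \cite{OA2} that no Dirichlet $L$-function has a zero in $\Re s > \frac78$.
Without it we obtain the same formula with error $O_A(x(\log x)^{-A})$ for every $A$.
Theorems \ref{thm:sharp} and \ref{thm:smooth} do not depend on \cite{OA2}.

All three theorems follow from Theorem \ref{thm:general}, which concerns arbitrary automorphic functions and uses neither Hecke operators nor a spectral gap.
The division into bilinear sums and sums of divisor type is that of \cite{Pit, ABL}, and our bound for the former has the same shape as the one which follows in integral weight from \cite[Theorem 2.6]{ABL}.
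When there are three long smooth variables, we put the shortest one into the level, as Topacogullari \cite{Top} did for $\tau_3(n)\tau(n+h)$.
Both kinds of sums are then read as a single Fourier coefficient of a product of two automorphic functions.
This point of view goes back to Selberg; for its formulation with Sobolev norms see \cite{BH, TT}.
We bound the coefficient by Cauchy's inequality against a Poincar\'e series.
A related use of Cauchy's inequality appears in \cite{GM}.

\section{Prerequisites}

The letter $\eps$ denotes an arbitrarily small positive number and $C$ a positive absolute constant; both may change from line to line.
We write $e(\xi) := e^{2\pi i \xi}$.
We fix a smooth function $\eta \ge 0$, supported in $[\frac12,2]$, such that $\sum_N \eta(\xi/N) = 1$ for $\xi \ge 1$, where $N$ runs over $1, 2, 4, \ldots$.
The inequality $\sum_{1 \le n \le N} (n,q) \le N\tau(q)$ is used without comment.

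For a real character $\chi$ modulo $c$ we have the bound of Weil and Sali\'e,
\begin{equation}\label{eq:weil}
\sum_{\substack{d \bmod c \\ (d,c)=1}} \chi(d)\, e\Big(\frac{m\overline d + nd}c\Big) \ll (m,n,c)^{\frac12} c^{\frac12+\eps};
\end{equation}
see \cite[Chapter 4]{Iwa} and \cite[Section 9]{KL}.

\subsection{Automorphic functions on the metaplectic group}

Let $G$ be the group of pairs $(g,j)$, where $g = \left(\begin{smallmatrix} a&b\\c&d \end{smallmatrix}\right) \in \SL_2(\R)$ and $j$ is a holomorphic square root of $cz+d$ on the upper half-plane $\HH$.
The product is
\[ (g_1,j_1)(g_2,j_2) := (g_1g_2,\, j_1(g_2z)j_2(z)), \]
and $G$ acts on $\HH$ and on row vectors through $\SL_2(\R)$.
Let $\bn(x)$, $\ba(y)$ and $\bk(\theta)$ be the one-parameter subgroups of $G$ lying over
\[ \begin{pmatrix} 1&x\\0&1 \end{pmatrix}, \quad \begin{pmatrix} y^{\frac12}&0\\0&y^{-\frac12} \end{pmatrix}, \quad \begin{pmatrix} \cos\theta&-\sin\theta\\ \sin\theta&\cos\theta \end{pmatrix}. \]
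Every element of $G$ is uniquely of the form $\bn(x)\ba(y)\bk(\theta)$ with $z = x+iy \in \HH$ and $\theta \in \R/4\pi\Z$.
In these coordinates, left multiplication by $(g,j)$ is the map
\begin{equation}\label{eq:action}
(z,\theta) \mapsto (gz,\, \theta + 2\arg j(z)).
\end{equation}

For $4 \mid R \mid Q$ let $\Gamma(Q,R)$ be the subgroup of $\SL_2(\Z)$ defined by $c \equiv 0 \pmod Q$ and $d \equiv 1 \pmod R$.
It does not contain $-I$, and its index is $\ll RQ^{1+\eps}$.
For $\gamma \in \Gamma(4,4)$ put
\[ \gamma^* := (\gamma, j_\gamma), \qquad j_\gamma(z) := \leg cd \sqrt{cz+d}, \]
with the principal branch of the root.
This is the automorphy factor of $\sum_n e(n^2z)$, so $\gamma \mapsto \gamma^*$ is a homomorphism \cite{Shi}.
The Kronecker symbol $\leg cd$ is multiplicative in $c$, and for $4 \mid c$, $c \ne 0$, it is a real character modulo $|c|$ in $d$.

Given a real character $\psi$ modulo $Q$, let $\A(Q,R,\psi)$ be the set of smooth functions $F$ on $G$ which satisfy
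\[ F(\gamma^* g) = \psi(d)F(g) \quad (\gamma \in \Gamma(Q,R)), \qquad F(g\bk(2\pi)) = (-1)^\iota F(g) \]
for some $\iota \in \{0,1\}$.
Note that $\bk(2\pi) = (I,-1)$ is central.
We abbreviate $\A(R) := \A(R,R,1)$, and define
\[ \widehat F(m,y) := \int_0^1 F(\bn(x)\ba(y)) e(-mx) \, dx. \]

Fix a basis of the Lie algebra of $G$, acting by differentiation on the right.
The letter $D$ always denotes a monomial of degree at most two in this basis, and
\[ \|F\| := \max_D \sup_{g \in G} |DF(g)|. \]
Left translation does not change this norm.
The adjoint action shows that right translation by $\ba(t)$ or $\bn(t)$ increases it by a factor $O((t+t^{-1})^2)$ or $O(1+t^4)$, respectively.
By Parseval's identity,
\begin{equation}\label{eq:parseval}
\sum_m (1+|m|y)^2 |\widehat F(m,y)|^2 \ll \|F\|^2.
\end{equation}

We need two standard operations.

\begin{lemma}\label{lem:operations}
Let $r, \ell \ge 1$ and $b$ be integers.
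\begin{enumerate}
\item If $F \in \A(Q,R,1)$, then $g \mapsto F(\ba(r)g)$ lies in $\A\big(Qr,R,\leg{4r}{\cdot}^\iota\big)$.
\item If $F \in \A(R)$, there is $F_{b,\ell} \in \A(R\ell^2,R\ell,1)$ with $\|F_{b,\ell}\| \le \|F\|$ and
\[ \widehat{F_{b,\ell}}(m,y) = \mathbf 1_{m \equiv b \, (\ell)} \, \widehat F(m,y). \]
\end{enumerate}
\end{lemma}

\begin{proof}
For $\gamma \in \Gamma(Qr,R)$ we have $\ba(r)\gamma^*\ba(r)^{-1} = \gamma_1^* \cdot \big(I,\leg rd\big)$, where $\gamma_1 \in \Gamma(Q,R)$ has bottom row $(c/r,d)$.
This gives (1).

For (2) take
\[ F_{b,\ell}(g) := \frac1\ell \sum_{\nu \bmod \ell} e\Big(-\frac{b\nu}\ell\Big) F\Big(\bn\Big(\frac\nu\ell\Big)g\Big). \]
Only the invariance has to be checked.
If $\gamma \in \Gamma(R\ell^2,R\ell)$, then conjugation by $\bn(\nu/\ell)$ turns $\gamma$ into a matrix $\gamma_2 \in \Gamma(R,R)$ with bottom row $(c,d')$, where $d' = d - \nu c/\ell$.
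It turns $j_\gamma$ into $\leg cd \sqrt{cz+d'}$.
Write $c = \ell^2c'$.
Then $4 \mid c'$ and $d' \equiv d \pmod{c'}$, so that $\leg cd = \leg{c'}d = \leg{c'}{d'} = \leg c{d'}$.
Hence the conjugate of $\gamma^*$ is $\gamma_2^*$.
\end{proof}

\subsection{A bound for a single Fourier coefficient}

The next lemma is the source of all cancellation in Section \ref{sec:cusp}.
Estimating the norm of a Poincar\'e series by \eqref{eq:weil} is the step which also underlies the classical density estimates for exceptional eigenvalues, see \cite[Section 16.5]{IK}.

\begin{lemma}\label{lem:coefficient}
Let $\Phi \in \A(Q,R,\psi)$, $0 < y \le 1$ and $H \in \Z \setminus \{0\}$, and put $\Gamma := \Gamma(Q,R)$.
Let $B$ be a $\Gamma$-invariant function on $\HH$ such that $|D\Phi(g)| \le B(gi)$ for all $D$, whenever $\frac y2 \le \Im(gi) \le 2y$.
Then
\[ \widehat\Phi(H,y) \ll \Big(\frac{Q|H|}y\Big)^\eps R^{\frac12} \Big( (Qy)^{\frac12} + (H,Q)^{\frac14} y^{\frac14} \Big) \langle B \rangle, \]
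where $\langle B \rangle^2$ is the mean of $B^2$ over $\Gamma \backslash \HH$ with respect to the hyperbolic measure $d\mu$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the union of the $\Gamma$-translates of the strip $\frac y2 \le \Im z \le 2y$.
For $\Psi \in \A(Q,R,\psi)$ put
\[ W_\Psi(v,\theta) := \int_0^1 \Psi(\bn(x)\ba(v)\bk(\theta)) e(-Hx) \, dx. \]
We first show that
\begin{equation}\label{eq:L2}
\int_0^{4\pi}\!\! \int_{y/2}^{2y} |W_\Psi(v,\theta)|^2 \, \frac{dv}v \, d\theta \ll \Delta \int_{\Gamma\backslash\Omega} \int_0^{4\pi} |\Psi(z,\theta)|^2 \, d\theta \, d\mu(z),
\end{equation}
where $\Delta := y + (|H|/y)^\eps (H,Q)^{\frac12} y^{\frac12} Q^{-1}$.

Expand $\Psi(z,\theta) = \sum_{k \in \Z} \Psi_k(z) e^{-ik\theta/2}$.
By Parseval's identity we may treat each $k$ separately, provided that the constants do not depend on $k$.
From \eqref{eq:action},
\[ \Psi_k(\gamma z) = \nu(\gamma,z)\Psi_k(z), \qquad \nu(\gamma,z) := \psi(d) \Big(\frac{j_\gamma(z)}{|j_\gamma(z)|}\Big)^k. \]
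Let $\omega$ be continuous and supported in $[\frac y2,2y]$, with $\int |\omega(v)|^2 \frac{dv}v = 1$.
Put
\[ p(x+iv) := v\,\omega(v)e(Hx), \qquad P(z) := \sum_{\gamma \in \Gamma_\infty\backslash\Gamma} \overline{\nu(\gamma,z)}\, p(\gamma z), \]
where $\Gamma_\infty$ is the group of integral translations.
Then $P$ is supported in $\Omega$, and unfolding gives
\[ \int_{\Gamma\backslash\Omega} \Psi_k \overline P \, d\mu = \int_{y/2}^{2y} \Big( \int_0^1 \Psi_k(x+iv)e(-Hx) \, dx \Big) \overline{\omega(v)} \, \frac{dv}v. \]
By Cauchy's inequality and duality, \eqref{eq:L2} follows once $\int_{\Gamma\backslash\HH} |P|^2 d\mu \ll \Delta$ is known.

We unfold this integral as well.
The identity coset contributes $\int |\omega|^2 dv \le 2y$.
For a given lower left entry $c \ne 0$ we split $d$ into classes modulo $c$, which extends the integration to all of $\HH$, and then replace $z$ by $z - d/c$.
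The result is a product $S_c I_c$, where
\[ S_c := \sum_{\substack{d \bmod |c|,\ (d,c)=1 \\ d \equiv 1 \, (R)}} \psi(d) \leg cd^k e\Big(\frac{H(d+\overline d)}c\Big),
\qquad |I_c| \le \int_\HH \Big| p(z)\, p\Big(\frac{-1}{c^2z}\Big) \Big| \, d\mu. \]
Writing the condition $d \equiv 1 \pmod R$ as an average of additive characters, we get $S_c \ll (H,c)^{\frac12}|c|^{\frac12+\eps}$ from \eqref{eq:weil}.

Let $\mathcal E$ be the set of $z$ for which both $z$ and $-1/(c^2z)$ lie in the strip.
It is stable under the measure preserving involution $z \mapsto -1/(c^2z)$, so that $|I_c| \le \int_{\mathcal E} |p|^2 d\mu$.
On $\mathcal E$ we have $|cz| \le 2$.
Hence $\mathcal E$ is empty unless $|c| \le 4/y$, and $|I_c| \le 8y/|c|$.
Altogether,
\[ \int_{\Gamma\backslash\HH} |P|^2 \, d\mu \ll y + y \sum_{\substack{0 < c \le 4/y \\ Q \mid c}} (H,c)^{\frac12} c^{-\frac12+\eps} \ll \Delta, \]
and \eqref{eq:L2} is proved.

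Now the one-dimensional Sobolev inequality, used in each variable, gives
\[ |\widehat\Phi(H,y)|^2 = |W_\Phi(y,0)|^2 \ll \sum_{\nu_1,\nu_2 \in \{0,1\}} \int_0^{4\pi}\!\! \int_{y/2}^{2y} \big| (v\partial_v)^{\nu_1} \partial_\theta^{\nu_2} W_\Phi \big|^2 \, \frac{dv}v \, d\theta. \]
Each derivative here is a linear combination of the functions $W_{D\Phi}$, with bounded coefficients depending only on $\theta$.
We apply \eqref{eq:L2} to $\Psi = D\Phi$.
As $|D\Phi| \le B$ above $\Omega$, and the area of $\Gamma\backslash\HH$ is $\ll RQ^{1+\eps}$, the lemma follows.
\end{proof}

Finally we record a simple estimate for lattice sums.

\begin{lemma}\label{lem:lattice}
Let $\bv$ run over the non-zero vectors of a plane lattice of covolume one, and let $\ell_0$ be their minimal length. Then, for $\varrho > 0$,
\[ \sum_{\bv \text{ primitive}} (1+\varrho|\bv|)^{-3} \ll 1 + \frac1{\varrho^2}, \qquad \sum_{\bv} (1+\varrho|\bv|)^{-3} \ll \frac1{\varrho\ell_0} + \frac1{\varrho^2}. \]
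\end{lemma}

\begin{proof}
The lattice lies on parallel lines at distance $1/\ell_0$ from each other, with spacing $\ell_0 \ll 1$ on each.
The line through the origin accounts for the first term in both bounds.
Off this line there are $O(r^2)$ vectors of length at most $r$, for every $r > 0$, which gives the second term.
\end{proof}

\section{Proof of Theorems \ref{thm:sharp} and \ref{thm:smooth}}\label{sec:cusp}

In this section $\alpha(n)$ stands for $\Lambda(n)$, $\mu(n)$ or $\tau_k(n)$, and implied constants may depend on $k$.
We prove the following general statement, and specialize it to cusp forms at the end.

\begin{thm}\label{thm:general}
Let $F \in \A(R)$, $X \ge 2$, $T \ge 1$ and $0 < |h| \le X$.
Let $w$ be smooth and supported in $[\frac1{2T},1]$, with $w^{(\nu)} \ll_\nu T^\nu$ for $\nu \ge 0$.
Then
\begin{equation}\label{eq:general smooth}
\sum_n \alpha(n)\, w\Big(\frac nX\Big) \widehat F\Big(h \pm n, \frac1X\Big) \ll R\, T^C \|F\| X^{\frac{15}{32}+\eps}.
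\end{equation}
Moreover, there is an absolute constant $\delta_0 \in (0,\frac1{32})$ such that, for all intervals $I \subseteq [1,X]$,
\begin{equation}\label{eq:general sharp}
\sum_{n \in I} \alpha(n) \widehat F\Big(h \pm n, \frac1X\Big) \ll R\, \|F\| X^{\frac12 - \delta_0}.
\end{equation}
\end{thm}

We normalize $\|F\| = 1$ and write
\[ f(m) := \widehat F(m,1/X). \]
By \eqref{eq:parseval} both sums are $\ll X^{\frac12+\eps}$, so we may assume that $R, T \le X$.

\subsection{Bilinear sums}

\begin{lemma}\label{lem:bilinear}
Let $1 \le N \le X$.
Let $b_m, b'_n \ll X^\eps$ be supported on $|m| \ll X/N$ and on positive $n \asymp N$, respectively.
Then
\[ \sum_{m,n} b_m b'_n f(h+mn) \ll R X^\eps \big( X^{\frac12}N^{-\frac12} + X^{\frac14}N^{\frac34} + X^{\frac38}N^{\frac38} \big). \]
\end{lemma}

\begin{proof}
By Cauchy's inequality, the square of the sum is
\[ \ll \frac{X^{1+\eps}}N \sum_{n_1,n_2 \asymp N} |\Sigma(n_1,n_2)|, \qquad \Sigma(n_1,n_2) := \sum_{m \in \Z} f(h+mn_1)\overline{f(h+mn_2)}. \]
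So it suffices to show that
\begin{equation}\label{eq:dispersion}
\sum_{n_1,n_2 \asymp N} |\Sigma(n_1,n_2)| \ll R^2X^\eps \big( 1 + N^{\frac52}X^{-\frac12} + N^{\frac74}X^{-\frac14} \big).
\end{equation}
Lemma \ref{lem:coefficient} gives $|f(h)|^2 \ll R^2X^{-\frac12+\eps}$.
Together with \eqref{eq:parseval}, this shows that the terms with $n_1 = n_2$ contribute
\[ \ll N|f(h)|^2 + \sum_{m \ne h} \tau(|m-h|)|f(m)|^2 \ll X^\eps\big(R^2NX^{-\frac12} + 1\big). \]

Now let $n_1 \ne n_2$, and write $\ell := (n_1,n_2)$ and $n_i = \ell r_i$.
With the function $F_{h,\ell}$ of Lemma \ref{lem:operations}, define
\[ \Phi(g) := F_{h,\ell}\big(\ba(r_2)\,g\,\ba(r_1/r_2)\big)\, \overline{F_{h,\ell}(\ba(r_1)g)}, \qquad y := \frac1{r_1X}, \qquad H := h(r_2-r_1). \]
That lemma shows that $\Phi \in \A(Rn_1n_2,R\ell,\psi)$ for a real character $\psi$.
Since $r_1 \asymp r_2$, we have $\|\Phi\| \ll 1$.
Furthermore,
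\[ \Phi(\bn(x)\ba(y)) = \sum_{m_1 \equiv m_2 \equiv h \, (\ell)} f(m_1)\overline{f(m_2)}\, e\big((r_2m_1 - r_1m_2)x\big). \]
The solutions of $r_2m_1 - r_1m_2 = H$ are $m_i = h + m'r_i$ with $m' \in \Z$, and the two congruences hold exactly when $\ell \mid m'$.
Therefore $\Sigma(n_1,n_2) = \widehat\Phi(H,y)$.

We have $H \ne 0$ and, as $r_2 - r_1$ is coprime to $r_1r_2$,
\[ (H,Rn_1n_2) \le R\,(h,n_1)(h,n_2)(r_2-r_1,\ell^2). \]
By symmetry we may assume $(h,n_2) \le (h,n_1)$.
Lemma \ref{lem:coefficient}, with a constant function $B$, then yields
\[ \Sigma(n_1,n_2) \ll RX^\eps\, \ell\, (h,n_1)^{\frac12} (r_2-r_1,\ell^2)^{\frac14} \big( N^{\frac12}X^{-\frac12} + (NX)^{-\frac14} \big). \]
Since
\[ \sum_{n_1 \ll N} (h,n_1) \sum_{\ell \mid n_1} \ell \sum_{0 < |r| \ll N/\ell} (r,\ell^2) \ll N^2X^\eps, \]
we arrive at \eqref{eq:dispersion}.
\end{proof}

\subsection{Sums with two smooth variables}

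\begin{lemma}\label{lem:two smooth}
Let $a \ge 1$ be an integer and let $1 \le U \le V$, where $X/T \ll aUV \ll X$.
Let $w_1, w_2$ be smooth and supported in $[\frac12,2]$, with $w_i^{(\nu)} \ll_\nu Z^\nu$ for some $Z \ge 1$.
Then
\[ \sum_{u,v} w_1\Big(\frac uU\Big) w_2\Big(\frac vV\Big) f(h \pm auv) \ll R\,(TZ)^C X^\eps \big( 1 + (h,a)^{\frac14}X^{\frac14}a^{-\frac12} \big). \]
\end{lemma}

\begin{proof}
Put $\varrho := (V/U)^{\frac12} \ge 1$ and
\[ \Xi(\xi_1,\xi_2) := w_1(\xi_1) \int w_2(t)e(\mp t\xi_2) \, dt, \qquad \Theta(g) := \varrho \sum_{\bv \in \Z^2 \setminus \{0\}} \Xi(\varrho\,\bv g). \]
The function $\Theta$ is left invariant under $\SL_2(\Z)$, and Poisson summation in $v$ gives
\[ \sum_{u,v} w_1\Big(\frac uU\Big) w_2\Big(\frac vV\Big) e(\mp uvx) = (UV)^{\frac12}\, \Theta\Big(\bn(x)\ba\Big(\frac1{UV}\Big)\Big). \]
Consequently the sum in the lemma equals $(UV)^{\frac12}\widehat\Phi(h,1/X)$, where
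\[ \Phi(g) := F(g)\,\Theta\big(\ba(a)\,g\,\ba(t_0)\big), \qquad t_0 := \frac X{aUV}. \]
Here $\Phi \in \A(Ra,R,1)$ and $1 \ll t_0 \ll T$.

Differentiating $\Theta$ on the right amounts to applying linear vector fields to $\Xi$, and these commute with the scaling by $\varrho$.
So $D\Theta$ has the same form as $\Theta$, with $\Xi$ replaced by a function which is $\ll Z^C(1+|\xi|)^{-3}$.
The shortest vector of $\Z^2g$ has length $\hgt(gi)^{-\frac12}$, where
\[ \hgt(z) := \max_{\gamma \in \SL_2(\Z)} \Im \gamma z, \qquad 1 \ll \hgt(z) \le \max\Big(\Im z, \frac1{\Im z}\Big). \]
Lemma \ref{lem:lattice} thus shows that $D\Theta(g) \ll Z^C\hgt(gi)^{\frac12}$.
The translation by $\ba(t_0)$ changes the derivatives and the height by factors $\ll T^C$.
Also $\hgt(az) \ll X$ if $\Im z \asymp 1/X$.
We may therefore use Lemma \ref{lem:coefficient} with $B$ a constant multiple of
\[ (TZ)^C \min(\hgt(az),X)^{\frac12}. \]
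The map $z \mapsto az$ conjugates $\Gamma(Ra,R)$ into a subgroup of finite index in $\SL_2(\Z)$.
So the mean of $\min(\hgt(az),X)$ equals the mean of $\min(\hgt(z),X)$ over the modular surface, which is $\ll \log X$.
We conclude that
\[ \widehat\Phi(h,1/X) \ll (TZ)^CX^\eps R^{\frac12} \big( (Ra/X)^{\frac12} + (h,Ra)^{\frac14}X^{-\frac14} \big), \]
and it remains to multiply by $(UV)^{\frac12} \ll (X/a)^{\frac12}$.
\end{proof}

\subsection{Use of Heath-Brown's identity}

Let $\mu_0$ be the restriction of $\mu$ to $[1,X^{\frac15}]$.
Heath-Brown's identity \cite{HB} states that on $[1,X]$,
\[ \mu = \sum_{j=1}^5 (-1)^{j-1} \binom5j \mu_0^{*j} * 1^{*(j-1)}. \]
Moreover $\Lambda = \mu * \log$ and $\tau_k = 1^{*k}$.
In each case, the left side of \eqref{eq:general smooth} becomes a bounded linear combination of sums over boundedly many variables $n_i$ with product $n$.
Each variable carries one of the weights $\mu_0$, $1$ and $\log$, and we call it smooth in the last two cases.

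We localize every variable by a factor $\eta(n_i/N_i)$.
This produces $O(X^\eps)$ blocks, in each of which $X/T \ll \prod_i N_i \ll X$.
We then separate the variables by writing
\[ w(\xi) = \int \tilde w(t)\,\xi^{it} \, dt, \qquad \tilde w(t) \ll_A \log(4T)\Big(1+\frac{|t|}T\Big)^{-A}. \]
For given $t$, the weight of a smooth variable is $O(\log X)$ times a function of the kind allowed in Lemma \ref{lem:two smooth}, with $Z = 1+|t|$.

Let $C_0$ be a sufficiently large constant.
Suppose first that a product $N$ of some of the $N_i$ lies in $[X^{\frac1{16}}, C_0X^{\frac14}]$.
We group these variables together and absorb the sign into the product of the others.
By Lemma \ref{lem:bilinear} the block is $\ll RX^{\frac{15}{32}+\eps}$.

Suppose now that there is no such product.
Then each $N_i$ is either less than $X^{\frac1{16}}$ or greater than $C_0X^{\frac14}$; we call the variable short or long accordingly.
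The product $N_0$ of the sizes of the short variables is less than $X^{\frac1{16}}$, since otherwise a partial product would lie in $[X^{\frac1{16}},X^{\frac18}]$.
The long variables are smooth, and there are at most three of them.
Let $u$ and $v$ be the two longest.
If there are fewer than two, we supply additional variables with weight $\eta(n)$, which is the indicator function of $n = 1$.
The product $a$ of the remaining variables has a coefficient $O(X^\eps)$ and satisfies
\[ a \ll N_0 (X/N_0)^{\frac13} \le X^{\frac38}. \]
Summing the bound of Lemma \ref{lem:two smooth} over $a$, we find that the block is $\ll R(TZ)^CX^{\frac7{16}+\eps}$.
Integration over $t$ now gives \eqref{eq:general smooth}.

For \eqref{eq:general sharp}, choose $w$ such that $w(n/X)$ agrees with the indicator function of $I$ for all but $O(X/T)$ integers $n$.
By \eqref{eq:parseval} these contribute $\ll X^{\frac12+\eps}T^{-\frac12}$, and we take $T$ to be a small power of $X$.
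This proves Theorem \ref{thm:general}.

\subsection{Application to cusp forms}

We take $\alpha = \Lambda$; the other choices are treated identically.
Let $\varphi^*(z)$ be $y^{\kappa/2}\varphi(z)$ if $\varphi$ is holomorphic, and $\varphi(z)$ otherwise.
By \eqref{eq:action}, the function $F_0(z,\theta) := \varphi^*(z)e^{-i\kappa\theta}$ lies in $\A(R)$, and $\|F_0\|$ is finite because $\varphi$ is cuspidal.
For $m \ne 0$ we have
\[ \widehat{F_0}(m,y) = \lambda(m)|m|^{-\frac12}\mathcal W(my), \]
where $\mathcal W(\xi)$ is $|\xi|^{\kappa/2}e^{-2\pi|\xi|}$ or a Whittaker function.
In both cases $\mathcal W(\xi) \ne 0$ for $|\xi| \ge \xi_0/2$, if $\xi_0$ is large enough.

Let $W$ be smooth and supported in $\frac12 \le |\xi| \le 2$.
Define a Schwartz function $K$ and a function $F_W \in \A(R)$ by
\[ \int K(t)e(\xi t) \, dt = \frac{|\xi|^{\frac12}W(\xi)}{\mathcal W(\xi_0\xi)}, \qquad F_W(g) := \int K(t)F_0(g\,\bn(t)\ba(\xi_0)) \, dt. \]
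Then
\begin{equation}\label{eq:FW}
\widehat{F_W}(m,y) = y^{\frac12}\lambda(m)W(my), \qquad \|F_W\| \ll \int |K(t)|(1+t^4) \, dt.
\end{equation}
In particular \eqref{eq:parseval} gives $\sum_{|m| \le M} |\lambda(m)|^2 \ll M$.
Hence higher prime powers contribute $O(x^{\frac34+\eps})$ to all our sums.

Let $X := x$ and $W(\xi) := \eta(|\xi|)$, and let $M \le 4x$ be a power of two.
The function $g \mapsto (M/x)^{\frac12}F_W(g\,\ba(x/M))$ has norm $\ll (x/M)^2$, and its $m$-th coefficient at height $1/x$ is $x^{-\frac12}\lambda(m)\eta(|m|/M)$.
In the first sum of Theorem \ref{thm:smooth} only $M \asymp x$ occurs, so \eqref{eq:general smooth} gives the stated bound.
From \eqref{eq:general sharp} and Cauchy's inequality we also get
\[ \sum_{n \le x} \Lambda(n)\lambda(h \pm n)\,\eta\Big(\frac{|h \pm n|}M\Big) \ll \min\Big( \Big(\frac xM\Big)^2x^{1-\delta_0},\, Mx^\eps \Big) \ll x^{1-\frac{\delta_0}3+\eps}. \]
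Summation over $M$ proves Theorem \ref{thm:sharp}.

Finally let $h$ be fixed.
It is enough to consider the sum over an interval $I \subseteq [0.6X,0.9X]$, where $X \ll x$ is large in terms of $h$.
Put $T_1 := X^{\frac1{144}}$.
Choose a bounded $W$ which agrees with the indicator function of $(h \pm I)/X$ except within $1/T_1$ of the endpoints, and which satisfies $\int |W^{(\nu)}| \ll T_1^{\nu-1}$ for $\nu \ge 1$.
Then $K(t) \ll \min(1,|t|^{-1},T_1^5|t|^{-6})$, so that $\|F_W\| \ll T_1^4$ by \eqref{eq:FW}.
We use \eqref{eq:general smooth} with a fixed $w$ equal to $1$ on $[0.55,0.95]$, and Cauchy's inequality near the endpoints.
This gives
\[ \sum_{n \in I} \Lambda(n)\lambda(h \pm n) \ll X^\eps\big( T_1^4X^{\frac{31}{32}} + XT_1^{-\frac12} \big) \ll X^{\frac{287}{288}+\eps}, \]
and completes the proof of Theorem \ref{thm:smooth}.

\section{Proof of Theorem \ref{thm:L}}

Put $X := 2x$.
By the convexity bound $\mathcal L(m) \ll m^{\frac14+\eps}$, we may replace the sum over primes by $\sum_{n \le x} \Lambda(n)\mathcal L(h \pm n)$.
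Throughout this section $q$ and $\ell$ are odd positive integers.

Let $g_s$ be the multiplicative function, supported on odd cube-free integers, with
\[ g_s(p) := -p^{-1-2s}, \qquad g_s(p^2) := p^{-1-2s} - 1. \]
For positive $m \equiv 2,3 \pmod 4$ we have
\[ \sum_{\ell \mid m} g_s(\ell) = \mu^2(m) \prod_{p \mid m,\ p > 2} \big(1-p^{-1-2s}\big). \]
If $m$ is also squarefree, then $\chi_{4m}$ is even and primitive, with conductor $4m$ and root number $1$.
We use the approximate functional equation \cite[Theorem 5.3]{IK}, and write each term of the Dirichlet series as a squarefree number times a square.
For all positive $m \equiv 2,3 \pmod 4$, this gives
\begin{equation}\label{eq:afe}
\mathcal L(m) = \frac1{\pi i} \int_{(1)} \mathcal K(s)\, m^{\frac s2} \sum_{\ell \mid m} g_s(\ell) \sum_q \frac{\mu^2(q)}{q^{\frac12+s}} \leg mq \, ds.
\end{equation}

We insert the partition of unity $\eta(q/Q)$.
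The terms with $Q > X^{\frac12+\eps}$ are negligible, as is seen by moving the contour far to the right.
For the others we move it to $\Re s = 1/\log X$, where $m^{s/2} \ll 1$ and $\mathcal K(s) \ll e^{-|s|/2}(\log X)^2$.
From now on $s$ lies on this line, and implied constants may depend polynomially on $1+|s|$.
We have to evaluate
\begin{equation}\label{eq:total}
\sum_\ell g_s(\ell) \sum_{Q \le X^{1/2+\eps}} \sum_q \eta\Big(\frac qQ\Big) \frac{\mu^2(q)}{q^{\frac12+s}} S(\ell,q),
\end{equation}
where, with $m = h \pm n$,
\[ S(\ell,q) := \sum_{\substack{n \le x,\ m > 0 \\ m \equiv 2,3 \, (4),\ \ell \mid m}} \Lambda(n)\, m^{\frac s2} \leg mq. \]
Set $L := X^{\delta_0/9}$, and let $Q_0$ be a power of two with $Q_0 \asymp X^{\frac12}L^{-2}$.
We treat the ranges $Q > Q_0$ and $Q \le Q_0$ separately.

\subsection{Auxiliary estimates}

Let
\[ \mathcal G(m,q) := \sum_{b \bmod q} \leg bq e\Big(\frac{bm}q\Big). \]
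For squarefree $q$ we have $\mathcal G(m,q) = \epsilon_q q^{\frac12}\leg mq$, where $\epsilon_q$ is $1$ or $i$ according as $q \equiv 1$ or $3 \pmod 4$.
Let $b_q \ll X^\eps$ be supported on a set $\mathcal Q$ of moduli $q \ll X^{\frac12+\eps}$.
Cauchy's inequality and the dual form of the additive large sieve \cite[Theorem 7.11]{IK} show that, for any numbers $u_m$,
\begin{equation}\label{eq:large sieve}
\sum_{m \le X} \Big| u_m \sum_q b_q \frac{\mathcal G(m,q)}q \Big| \ll X^{\frac12+\eps} \Big( \sum_{m \le X} |u_m|^2 \Big)^{\frac12} \Big( \sum_{q \in \mathcal Q} \frac1q \Big)^{\frac12}.
\end{equation}

We have $|g_s(\ell)| \le \tau(\ell)$ and $\sum_\ell |g_s(\ell)|\ell^{-\frac12-\eps} \ll 1$.
Therefore
\[ \sum_{m \le X} \Big( \sum_{\ell \mid m,\ \ell > L} |g_s(\ell)| \Big)^2 \ll X^{1+\eps} \sum_{\ell > L} \frac{|g_s(\ell)|}\ell \ll X^{1+\eps}L^{-\frac12}. \]
By \eqref{eq:large sieve} we may restrict \eqref{eq:total} to $\ell \le L$, with an error $O(X^{1+\eps}L^{-\frac14})$.

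\subsection{The case $Q > Q_0$}

Here we write
\[ \frac{\mu^2(q)}{q^{\frac12}} \leg mq = \overline{\epsilon_q}\, \frac{\mathcal G(m,q)}q \sum_{k^2 \mid q} \mu(k). \]
By \eqref{eq:large sieve}, the terms with $k > L$ contribute $O(X^{1+\eps}L^{-\frac12})$.
Fix an odd $k \le L$ and $q_0 \in \{1,3\}$.
The conditions $k^2 \mid q$ and $q \equiv q_0 \pmod 4$ say that $4q$ lies in one class $c_0$ modulo $16k^2$.
We will recognize the sum over these $q$ as a Fourier coefficient of an incomplete Eisenstein series.

Fix a Schwartz function $K$ with $\int K(t)e(-\xi t)\,dt = 1$ for $0 \le \xi \le 1$, and put
\[ \varrho := \frac{X^{\frac12}}{4Q}, \qquad \Xi(\xi_1,\xi_2) := \eta(\xi_1)\,\xi_1^{-1-s}K\Big(\frac{\xi_2}{\xi_1}\Big). \]
If $g \in G$ has bottom row $(c,d)$ and second component $\pm\sqrt{cz+d}$, let
\[ \Xi^*(g) := \pm\,\Xi(\varrho c,\varrho d). \]
This function is left invariant under all $\bn(x)$.
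It is smooth, because $c \ge 1/(2\varrho)$ on its support.
Define
\[ F(g) := \sum_{\substack{\gamma \in \Gamma_\infty\backslash\Gamma(4,4) \\ c \equiv c_0 \, (16k^2)}} \Xi^*(\gamma^*g), \]
where $c$ is the lower left entry of $\gamma$.
Right multiplication by $\Gamma(16k^2,16k^2)$ permutes these cosets, so $F \in \A(16k^2)$.
Their bottom rows are distinct primitive vectors.
As in the proof of Lemma \ref{lem:two smooth}, differentiation only replaces $\Xi$ by another Schwartz function.
Lemma \ref{lem:lattice} thus gives
\[ \|F\| \ll 1 + \varrho^{-2} \ll X^\eps. \]

At $g = \bn(\xi)\ba(1/X)$ only positive $c = 4q$ contribute, and
\[ \Xi^*(\gamma^*g) = \leg{4q}d \eta\Big(\frac qQ\Big) \Big(\frac qQ\Big)^{-1-s} K\Big(X\Big(\xi+\frac d{4q}\Big)\Big). \]
The classes $d \bmod 4q$ with $d \equiv 1 \pmod 4$ are represented by $d = 4b+q^2$ with $0 \le b < q$.
Quadratic reciprocity gives $\leg{4q}d = \leg bq$, and so
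\[ \sum_{\substack{d \bmod 4q \\ d \equiv 1 \, (4)}} \leg{4q}d e\Big(\frac{md}{4q}\Big) = i^{mq}\,\mathcal G(m,q). \]
It follows that, for $1 \le m \le X$,
\[ \sum_{\substack{q \equiv q_0 \, (4) \\ k^2 \mid q}} \eta\Big(\frac qQ\Big) \frac{\mathcal G(m,q)}{q^{1+s}} = \frac X{Q^{1+s}}\, i^{-mq_0}\, \widehat F\Big(m,\frac1X\Big). \]

The congruences in $S(\ell,q)$ restrict $m$ to two classes $b$ modulo $4\ell$, and $i^{-mq_0}$ is constant on each.
We apply \eqref{eq:general sharp} to $F_{b,4\ell} \in \A(256k^2\ell^2)$, and insert the factor $m^{s/2}$ by partial summation.
The terms with $Q > Q_0$ and $k,\ell \le L$ therefore contribute
\[ \ll X^\eps \sum_{k,\ell \le L} \frac X{Q_0}\, k^2\ell^2 X^{\frac12-\delta_0} \ll L^8X^{1-\delta_0+\eps} = X^{1+\eps}L^{-1}. \]

\subsection{The case $Q \le Q_0$}

The weight $\sum_{Q \le Q_0} \eta(q/Q)$ equals $1$ for $q \le Q_0$ and vanishes for $q \ge 2Q_0$.
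By \eqref{eq:large sieve}, the moduli with $(q,h) > L$ contribute $O(X^{1+\eps}L^{-\frac12})$, and we discard them.
We may assume that $q$ is squarefree and that $(\ell,q) = 1$, as $S(\ell,q) = 0$ if $(\ell,q) > 1$.

The integers $n$ with $(n,2\ell q) > 1$ contribute $O((\log X)^2)$ to $S(\ell,q)$.
For the other $n$ we expand into Dirichlet characters,
\[ \mathbf 1_{m \equiv 2,3 \, (4)}\, \mathbf 1_{\ell \mid m} \leg mq = \sum_{\chi \bmod 4\ell q} \beta_\chi\, \chi(n), \]
and compute $\beta_\chi$ by the Chinese remainder theorem.
The condition modulo $4$ selects exactly one odd class for $n$.
The condition modulo $\ell$ selects one reduced class if $(\ell,h) = 1$, and none otherwise.
At a prime $p \mid q$ with $p \nmid h$, the local coefficient is a Jacobi sum divided by $p-1$.
It is at most $p^{\frac12}/(p-1)$ in absolute value, and equals $-\leg hp/(p-1)$ for the trivial character.
At a prime $p \mid (q,h)$ the local function is $\leg{\pm n}p$.
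Thus, with Euler's function $\phi$,
\begin{equation}\label{eq:beta}
|\beta_\chi| \le \frac{q^{\frac12}(q,h)^{\frac12}}{\phi(\ell q)}, \qquad \beta_{\chi_0} = \mathbf 1_{(\ell,h)=1}\, \frac{\mu(q)}{2\phi(\ell)\phi(q)} \leg hq,
\end{equation}
and $\beta_\chi = 0$ unless $(q,h)$ divides the conductor of $\chi$.

For a primitive character $\chi$ modulo $r$ put
\[ \mathcal R(\chi) := (\log X)^2 + \max_{t \le X} \Big| \sum_{n \le t} \Lambda(n)\chi(n) - \mathbf 1_{r=1}\,t \Big|. \]
We replace $S(\ell,q)$ by
\[ \beta_{\chi_0}J(s), \qquad J(s) := \int_{\substack{0<t<x \\ h \pm t > 0}} (h \pm t)^{\frac s2} \, dt. \]
By \eqref{eq:beta} and partial summation, the total error is
\begin{align*}
&\ll \log X \sum_{\ell \le L} \sum_{q \le 2Q_0} \frac{\tau(\ell)}{\phi(\ell q)} \sum_{r \mid 4\ell q} \min(r,L)^{\frac12} \sideset{}{^*}\sum_{\chi \bmod r} \mathcal R(\chi) \\
&\ll (\log X)^C \sum_{r \le 8LQ_0} \frac{\tau(r)^2\min(r,L)^{\frac12}}r \sideset{}{^*}\sum_{\chi \bmod r} \mathcal R(\chi),
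\end{align*}
where the star indicates primitive characters.
Vaughan's mean value theorem \cite[Chapter 28]{Dav} implies that, for $1 \le Y \le X$,
\[ \sum_{r \le Y} \ \sideset{}{^*}\sum_{\chi \bmod r} \mathcal R(\chi) \ll \big( X + X^{\frac56}Y + X^{\frac12}Y^2 \big)(\log X)^4. \]
We use this on dyadic ranges of $r$ above a parameter $r_0$.
Since $Q_0 \asymp X^{\frac12}L^{-2}$, the error is
\[ \ll (\log X)^C \Big( r_0^2 \max_{r \le r_0} \max_{\chi \bmod r} \mathcal R(\chi) + Xr_0^{-\frac13} \Big) + X^{\frac56+\eps}L^{\frac12} + X^{1+\eps}L^{-\frac12}. \]

By \cite{OA2}, Dirichlet $L$-functions do not vanish for $\Re s > \frac78$.
The explicit formula then gives $\mathcal R(\chi) \ll X^{\frac78+\eps}$, and with $r_0 := X^{\frac1{20}}$ every term above saves a power of $X$.
If we use the Siegel--Walfisz theorem instead, with $r_0$ a large power of $\log X$, the error is $O_A(X(\log X)^{-A})$.

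\subsection{The main term}

It remains to sum $\beta_{\chi_0}J(s)$ over $\ell$ and $q$.
The moduli discarded above have $\beta_{\chi_0} = 0$.
Extending both sums to infinity costs $O(X^{1+\eps}(L^{-\frac12}+Q_0^{-\frac12}))$.
By \eqref{eq:beta}, and since $(\ell,q) = 1$, the completed sum is
\[ \frac{J(s)}2 \prod_{p \nmid 2h} \bigg( 1 + \frac{g_s(p)}{p-1} + \frac{g_s(p^2)}{p(p-1)} - \leg hp \frac1{(p-1)p^{\frac12+s}} \bigg) = \frac12 J(s)E_h(s). \]
In view of \eqref{eq:afe}, the main term is therefore
\[ \frac1{2\pi i} \int_{(1/\log X)} \mathcal K(s)E_h(s)J(s) \, ds. \]
The product $E_h(s)$ is holomorphic and bounded for $\Re s \ge -\frac14$, uniformly in $h$.
We move the contour to $\Re s = -\frac14$, where $J(s) \ll X^{\frac78}$.
The only pole crossed is the one at $s = 0$, and its residue is
\[ \int_{\substack{0<t<x \\ h \pm t > 0}} P_h(\log(h \pm t)) \, dt. \]
This proves Theorem \ref{thm:L}.

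\end{document}
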